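\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}[thm]{Claim}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{proc}[thm]{Procedure}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\MI}{\mathbb{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\numberwithin{equation}{section}

\title{DP-Coloring of Sparse Random Graphs from Arbitrary Covers}
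\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Random covers give the standard lower bound on the DP-chromatic number of a graph. For sparse random graphs, the known upper bounds are larger by a factor of $2$. We show that for these graphs, coloring from all covers is possible almost as soon as coloring from a random cover is. Let $G$ be the Erd\H{o}s--R\'enyi graph $G(n,d/n)$ or the random $d$-regular graph. If $k$ is large and $d\leq(2k-1)\ln k-C_0$, where $C_0$ is an absolute constant, then with high probability $G$ is colorable from \emph{every} $k$-fold cover. This is optimal up to the value of $C_0$. Consequently, for all large fixed $d$ outside a set of density zero, the chromatic, list chromatic, and DP-chromatic numbers of $G$ are exactly equal with high probability, and for the remaining large $d$ they differ by at most $1$. For almost all constant degrees, this confirms a suggestion of Alon, Krivelevich, and Sudakov about list coloring. It also shows that Bernshteyn's lower bound $(1/2-o(1))d/\ln d$ is attained by $d$-regular graphs of arbitrarily large girth.
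\end{abstract}

\section{Introduction}

\subsection{Terminology and notation}

\noindent Graphs are finite and simple, $[k]=\{1,\ldots,k\}$, and $e(G)=|E(G)|$. We write $G(n,p)$ for the binomial random graph and $G_{n,d}$ for the uniformly random $d$-regular graph (with $dn$ even), both on $V=[n]$. An event holds \emph{with high probability}, or \emph{w.h.p.}, if its probability tends to $1$ as $n\to\infty$ with all other parameters fixed.

The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector or the Frobenius norm of a matrix, $\preceq$ is the positive semidefinite order, $J$ is the all-ones matrix, and $\Pi_U$ is the orthogonal projection onto a subspace $U$. Entropy and mutual information are denoted by $\Ent$ and $\MI$. If $X$ takes values in a finite set $\Omega$, then $D(X)=\ln|\Omega|-\Ent(X)$ is its divergence from the uniform distribution. We apply $D$ to distributions as well.

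\subsection{Ordinary, list, and DP-coloring}

\noindent A \emph{cover} of a graph $G$ is a pair $\mathcal H=(L,H)$, where $H$ is a graph whose vertices, called \emph{colors}, are partitioned into \emph{lists} $L(v)$, $v\in V(G)$. For each $uv\in E(G)$, the graph $H$ has a matching between $L(u)$ and $L(v)$, and it has no other edges. The cover is \emph{$k$-fold} if all lists have size $k$. A \emph{transversal} $\sigma$ selects a color $\sigma_v\in L(v)$ for every $v$, and an edge $uv$ is a \emph{conflict} of $\sigma$ if $\sigma_u\sigma_v\in E(H)$. We call $G$ \emph{$\mathcal H$-colorable} if some transversal has no conflicts. The \emph{DP-chromatic number} $\chi_{DP}(G)$, defined by Dvo\v{r}\'ak and Postle \cite{DP}, is the least $k$ for which this holds for all $k$-fold covers. List assignments are special cases of covers, so the chromatic and list chromatic numbers satisfy
\[
\chi(G)\,\leq\,\chi_\ell(G)\,\leq\,\chi_{DP}(G).
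\]

Bernshteyn \cite{B16,B19} proved that every triangle-free $d$-regular graph satisfies
\begin{equation}\label{eq:gap}
(1/2-o(1))\frac{d}{\ln d}\,\leq\,\chi_{DP}(G)\,\leq\,(1+o(1))\frac{d}{\ln d}\qquad\text{as }d\to\infty.
\end{equation}
The upper bound extends a theorem of Molloy \cite{Molloy}. The lower bound comes from a \emph{random $k$-fold cover}, in which the matchings are independent uniformly random perfect matchings.

\subsection{Random covers and random graphs}

\noindent Bernshteyn, Dominik, Kaul, and Mudrock \cite{BDKM} studied random covers systematically. They showed that for sufficiently dense graphs of maximum density $\rho$, colorability from a random cover has a sharp threshold at $\rho/\ln\rho$, and that for very sparse graphs the density alone does not determine the threshold. One would like to know how far a random cover is from the worst one. Dvo\v{r}\'ak and Yepremyan \cite{DY} considered this problem for dense random graphs. For random graphs of constant degree, to our knowledge, the factor of $2$ in \eqref{eq:gap} has not been improved.

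The ordinary chromatic number of these graphs is understood much better. Put
\[
d_k\,=\,(2k-1)\ln k.
\]
If $d>d_k$, then w.h.p.\ neither $G(n,d/n)$ nor $G_{n,d}$ is $k$-colorable \cite{AN,AM}. Following work of Achlioptas and Naor \cite{AN} and Kemkes, P\'erez-Gim\'enez, and Wormald \cite{KPW}, $k$-colorability for large $k$ and $d\leq d_k-O(1)$ was proved by Coja-Oghlan and Vilenchik \cite{CV} for $G(n,d/n)$ and by Coja-Oghlan, Efthymiou, and Hetterich \cite{CEH} for $G_{n,d}$.

For list coloring, Alon, Krivelevich, and Sudakov \cite{AKS} conjectured that w.h.p.\ $\chi_\ell(G(n,p))=(1+o(1))\chi(G(n,p))$ when $np\to\infty$, and suggested that the two numbers may even be equal. Wang and Zeng \cite{WZ} recently proved the conjecture, and left open the question of equality and the size of the difference.

\subsection{Outline of the results}

\subsubsection{DP-colorability and degree}

\noindent Our main result says that all covers can be colored almost up to the point where ordinary coloring becomes impossible.

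\begin{thm}\label{thm:main}
There are absolute constants $C_0$ and $k_0$ with the following property. Fix $k\geq k_0$ and $3\leq d\leq d_k-C_0$, and let $G$ be $G(n,d/n)$ or $G_{n,d}$. Then w.h.p.\ $G$ is $\mathcal H$-colorable for every $k$-fold cover $\mathcal H$.
\end{thm}

\begin{cor}\label{cor:equal}
Fix a sufficiently large $d$, and let $G$ be $G(n,d/n)$ or $G_{n,d}$. Then w.h.p.\ $\chi_{DP}(G)\leq\chi(G)+1$. If $d_{k-1}<d\leq d_k-C_0$, then w.h.p.
\[
\chi(G)\,=\,\chi_\ell(G)\,=\,\chi_{DP}(G)\,=\,k.
\]
\end{cor}

Since $d_k-d_{k-1}\sim2\ln k$, the degrees not covered by the second statement have density zero, both among the reals and among the integers.

\subsubsection{Random covers and graphs of large girth}

\noindent For the degrees covered by that statement, the probability of colorability from a random cover passes from exponentially small to exactly $1$ when a single color is added.

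\begin{cor}\label{cor:random}
Let $k$ be large, let $d_{k-1}<d\leq d_k-C_0$, and let $G$ be $G(n,d/n)$ or $G_{n,d}$. Then w.h.p.\ $G$ is colorable from a random $(k-1)$-fold cover with probability $e^{-\Omega(n)}$, and from a random $k$-fold cover with probability $1$.
\end{cor}

We also find that the constant $1/2$ in \eqref{eq:gap} cannot be increased.

\begin{cor}\label{cor:girth}
There are $d$-regular graphs of arbitrarily large girth whose DP-chromatic number is $(1/2+o(1))d/\ln d$ as $d\to\infty$.
\end{cor}

Our proofs require $d$ to be fixed and use the randomness of $G$ throughout. They do not decide whether the upper bound in \eqref{eq:gap} can be improved for all triangle-free graphs.

\subsubsection{The method}

\noindent The cover is chosen after the graph, and there are exponentially many covers, so the Second Moment Method does not give a small enough failure probability. We use instead that a cover can be described with $O(n)$ bits, while the graph needs order $n\ln n$ bits. Thus, knowing the cover is of little help in predicting the edges.

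After collecting some properties of random graphs in \S\ref{sec:prelim}, we show in \S\ref{sec:few} that every cover has a transversal with $o(n)$ conflicts. To do so, we add the edges one at a time and follow a weighted count of transversals. An entropy inequality shows that, while this count is large, the colors of almost all pairs of vertices are nearly independent and uniform. The next edge is rarely an exceptional pair, and so the count stays large. In \S\ref{sec:none} we remove the remaining conflicts without adding colors. We show that an uncolorable cover either yields a slightly smaller cover that forces linearly many conflicts, or yields an improbably short description of $G$. The corollaries are deduced in \S\ref{sec:cor}.

\section{Properties of sparse random graphs}\label{sec:prelim}

\noindent From now on $k$ is a fixed, sufficiently large integer, and $n$ is large in terms of all fixed parameters. Unless stated otherwise, implied constants may depend on these parameters. Set
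\[
\Delta\,=\,2.2\,k\ln k\qquad\text{and}\qquad\Lambda\,=\,d_k-25.
\]
Let $G$ be as in Theorem~\ref{thm:main}. In the binomial case we may assume, by monotonicity, that $d=d_k-C_0$. Let $G_0$ be obtained from $G$ by deleting all edges that meet a vertex of degree greater than $\Delta$.

\subsection{Density and spectrum}

\begin{lem}\label{lem:basic}
There is $C=C(k)$ such that every graph $\Gamma$ on $V$ with at most $\Delta n$ edges satisfies
\begin{equation}\label{eq:weight}
\Prob(\Gamma\subseteq G)\,\leq\,C^n\,n^{-e(\Gamma)}.
\end{equation}
If the absolute constant $C_0$ is large enough, then w.h.p.\ the following hold.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item\label{it:trim} $e(G)-e(G_0)\leq k^{-40}n$. In particular, $e(G)\leq\Delta n$.
\item\label{it:sparse} Every set $S$ of at most $k^{-7}n$ vertices spans at most $\frac54|S|$ edges of $G$.
\item\label{it:spec} The adjacency matrix $A_0$ of $G_0$ satisfies $A_0\preceq\Lambda\,\Id$ and $A_0\preceq\frac{\Delta}{n}J+k^{0.55}\,\Id$.
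\end{enumerate}
\end{lem}

\begin{proof}
The bound \eqref{eq:weight} is immediate for $G(n,d/n)$. There are $n^{dn/2}e^{O(n)}$ graphs on $V$ that are $d$-regular \cite{Wormald}. At most $n^{2j}/j!\leq n^je^n$ of them contain $\Gamma$, where $j=dn/2-e(\Gamma)$. This gives \eqref{eq:weight} for $G_{n,d}$.

Part \ref{it:trim} is trivial for $G_{n,d}$. In $G(n,d/n)$, the sum of the degrees exceeding $\Delta$, divided by $n$, converges in probability to $\E(Y\one[Y>\Delta])$, where $Y$ is Poisson with mean $d$. This is exponentially small in $d$, as $\Delta\geq1.1d$.

In both models, any $t\leq n/4$ given pairs are all edges with probability $O((2d/n)^t)$; for $G_{n,d}$, use the configuration model \cite{Wormald}. So \ref{it:sparse} fails with probability $O\big(\sum_{1\leq s\leq k^{-7}n}(10d^{5/4}(s/n)^{1/4})^s\big)=o(1)$.

For \ref{it:spec}, we use that w.h.p.\ $A_0-\frac dnJ$ has operator norm at most $C_1\sqrt d$, for an absolute constant $C_1$. For $G_{n,d}$, this follows from Friedman's theorem \cite{Friedman}. For $G(n,d/n)$, it follows from a theorem of Le, Levina, and Vershynin \cite{LLV}, extending \cite{FO}: w.h.p., if we delete the edges meeting any set of at most $10n/d$ vertices and are left with maximum degree $d'$, then the new adjacency matrix differs from the expectation of the original one by at most an absolute constant times $\sqrt d+\sqrt{d'}$ in operator norm. The second inequality in \ref{it:spec} follows. The first is trivial for $G_{n,d}$. For $G(n,d/n)$, let $x$ be a unit vector whose component orthogonal to the constants has length $\beta$. W.h.p.\ the average degree is at most $d+1$, and then
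\[
x^\top A_0x\,\leq\,(d+1)(1-\beta^2)+2C_1\sqrt d\,\beta+C_1\sqrt d\,\beta^2\,\leq\,d+1+2C_1^2.
\]
So we may take $C_0=26+2C_1^2$.
\end{proof}

\subsection{Entropy inequalities}

\noindent For a random element $\sigma$ of $[q]^V$, let
\[
\iota(\sigma)\,=\,n^{-2}\sum_{u,v\in V}\MI(\sigma_u;\sigma_v).
\]
Define $\iota(\sigma\mid\sigma_S)$ in the same way, using mutual information conditional on $\sigma_S=(\sigma_v)_{v\in S}$. The following \emph{pinning lemma} is due to Montanari \cite{Montanari} and Raghavendra and Tan \cite{RT}.

\begin{lem}\label{lem:pin}
For every integer $t\geq1$, there is $S\subseteq V$ with $|S|<t$ and $\iota(\sigma\mid\sigma_S)\leq(\ln q)/t$.
\end{lem}

\begin{proof}
Let $v,v_1,v_2,\ldots$ be independent uniform vertices, let $S_j=\{v_1,\ldots,v_j\}$, and let $h_j$ be the average of $\Ent(\sigma_v\mid\sigma_{S_j})$. Then $0\leq h_j\leq\ln q$, and $h_j-h_{j+1}$ is the average of $\iota(\sigma\mid\sigma_{S_j})$. Now sum over $0\leq j<t$.
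\end{proof}

The next lemma is a finite form of the edge--vertex entropy inequality for random regular graphs; see Backhausz and Szegedy \cite{BS}. The random labeling in it may depend on $G$ in any way.

\begin{lem}\label{lem:EV}
Let $q=k^2$. For every $\epsilon>0$, there is $T$ such that w.h.p.\ every random element $\sigma$ of $[q]^V$ satisfies
\begin{equation}\label{eq:EV}
\sum_{uv\in E(G_0)}\MI(\sigma_u;\sigma_v)\,\leq\,\sum_{v\in V}\Ent(\sigma_v)-\Ent(\sigma)+\epsilon n+Tn\,\iota(\sigma).
\end{equation}
\end{lem}

\begin{proof}
We choose a small $\delta>0$, then a large integer $R$, and then a small $\zeta>0$. By compactness, there are finite sets $\mathcal N_1$ and $\mathcal N_2$ of strictly positive distributions on $[q]$ and $[q]^2$ such that every distribution on $[q]$ or $[q]^2$ is pointwise at most $e^\delta$ times one of them.

Given $\lambda\in\mathcal N_1^V$, write $\lambda(x)=\prod_v\lambda_v(x_v)$ for $x\in[q]^V$. For $u<v$, $\nu\in\mathcal N_2$, and a tuple $\mathbf x=(x^1,\ldots,x^R)$ of elements of $[q]^V$, define
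\[
r_{uv}^\nu(x)\,=\,\frac{e^{-3\delta}\,\nu(x_u,x_v)}{\lambda_u(x_u)\lambda_v(x_v)}\qquad\text{and}\qquad w_{uv}(\mathbf x)\,=\,\sum_{\nu\in\mathcal N_2}\prod_{i=1}^Rr_{uv}^\nu(x^i).
\]
Call $\mathbf x$ \emph{$\lambda$-typical} if $\sum_{u<v}w_{uv}(\mathbf x)\leq n^2$. For a graph $\Gamma$ on $V$, put
\[
Y(\Gamma)\,=\,\sum_\lambda\ \sum_{\mathbf x\ \lambda\text{-typical}}\ \prod_{i=1}^R\lambda(x^i)\prod_{uv\in E(\Gamma)}w_{uv}(\mathbf x).
\]
For a typical tuple, $\sum_\Gamma\prod_{uv\in E(\Gamma)}(w_{uv}/n)=\prod_{u<v}(1+w_{uv}/n)\leq e^n$. So \eqref{eq:weight} gives $\E Y(G_0)\leq(Ce|\mathcal N_1|)^n$. Hence w.h.p.\ $Y(G_0)\leq e^{C'n}$, where $C'$ does not depend on $R$. Fix such a graph $G_0$.

If $\iota(\sigma)>\zeta$, then \eqref{eq:EV} holds with $T=\Delta\ln q/\zeta$, so suppose that $\iota(\sigma)\leq\zeta$. Let $P$ be the law of $\sigma$. Choose $\lambda_v\in\mathcal N_1$ and $\nu_{uv}\in\mathcal N_2$ so that $e^\delta\lambda_v$ and $e^\delta\nu_{uv}$ dominate the laws of $\sigma_v$ and $(\sigma_u,\sigma_v)$. Let $\mathbf x$ consist of $R$ independent samples from $P$. By Pinsker's inequality, $\E r^\nu_{uv}(\sigma)\leq e^{-\delta}+O(\MI(\sigma_u;\sigma_v)^{1/2})$ for all $\nu$. Therefore
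\[
\E\sum_{u<v}w_{uv}(\mathbf x)\,\leq\,n^2\big(|\mathcal N_2|e^{-\delta R}+O_R(\sqrt\zeta)\big)\,\leq\,n^2/4,
\]
and $\mathbf x$ is $\lambda$-typical with probability at least $3/4$. Now let
\[
\xi(x)\,=\,\ln\frac{\lambda(x)}{P(x)}+\sum_{uv\in E(G_0)}\ln r_{uv}^{\nu_{uv}}(x).
\]
In the rest of the proof, implied constants do not depend on $R$. Since $P(\sigma)<q^{-n}e^{-t}$ with probability at most $e^{-t}$, we have $\E\xi(\sigma)^2=O(n^2)$. By Chebyshev's inequality, with probability at least $1/2$ the tuple $\mathbf x$ is typical and $\sum_i\xi(x^i)\geq R\,\E\xi(\sigma)-O(n\sqrt R)$. As
\[
e^{C'n}\,\geq\,Y(G_0)\,\geq\,\E\Big(\one[\mathbf x\text{ is $\lambda$-typical}]\,\exp\sum_i\xi(x^i)\Big),
\]
we get $\E\xi(\sigma)\leq O(n/\sqrt R)\leq\delta n$. On the other hand, the choice of $\lambda_v$ and $\nu_{uv}$, together with $-\E\ln\lambda_v(\sigma_v)\geq\Ent(\sigma_v)$, gives
\[
\E\xi(\sigma)\,\geq\,\Ent(\sigma)-\sum_v\big(\Ent(\sigma_v)+\delta\big)+\sum_{uv\in E(G_0)}\big(\MI(\sigma_u;\sigma_v)-4\delta\big).
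\]
This proves \eqref{eq:EV} when $\delta$ is small enough.
\end{proof}

By a diagonal argument, there is a sequence $\epsilon_n\to0$ such that w.h.p.\ \eqref{eq:EV} holds with $(\epsilon,T)=(\epsilon_n,n^{1/4})$. We assume from now on that $G$ has this property, that it satisfies the conclusion of Lemma~\ref{lem:EV} for $\epsilon=k^{-30}$, and that it satisfies Lemma~\ref{lem:basic}\ref{it:trim}--\ref{it:spec}.

Our last tool is a relative of the entropy--energy inequalities in \cite{AN,CV}. Here and below we use the function
\[
\phi(s)\,=\,(1+s)\ln(1+s)-s,\qquad s\geq-1.
\]
The ratio $\phi(s)/s^2$ is decreasing, and $\phi(s)\geq s^2/(2+2s/3)$. A distribution $a$ on $[k]$ satisfies $D(a)=\frac1k\sum_j\phi(ka(j)-1)$.

\begin{lem}\label{lem:stoch}
Let $\rho$ be a distribution on $[k]^2$ with uniform marginals, viewed as a matrix, and let $t=k^2\|\rho-k^{-2}J\|^2/(k-1)$. Then $0\leq t\leq1$ and
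\[
D(\rho)\,\geq\,\Big(\ln k-\frac{10}{k}\Big)t+\frac{t(1-t)}{40}.
\]
\end{lem}

\begin{proof}
Let $a_1,\ldots,a_k$ be the rows of the doubly stochastic matrix $k\rho$. Then $D(\rho)$ is the average of the numbers $D(a_i)$, and $t$ is the average of the numbers $t_i=(k\|a_i\|^2-1)/(k-1)\in[0,1]$.

Call $a_i$ \emph{peaked} if its largest entry is $1-y_i$ with $y_i\leq0.1$. For such a row, with $y=y_i$, we have $D(a_i)\geq(1-y)\ln k-y\ln(e/y)$ and $t_i\leq1-2y+2y^2$. Hence
\[
D(a_i)-t_i\ln k-y\,\geq\,y\big(\ln(ky)-2y\ln k-2\big)\,\geq\,-8/k.
\]
Indeed, the middle expression is positive if $y\geq k^{-1/2}$, and otherwise it is at least $y(\ln(ky)-3)\geq-e^2/k$. A peaked row also has $t_i\geq\max\{0.8,\,1-3y_i\}$. For a row that is not peaked,
\[
D(a_i)\,\geq\,\frac{\phi(0.9k)}{(0.9k)^2}\,(k-1)t_i\,\geq\,1.1\,t_i\ln k,
\]
and so $D(a_i)-t_i\ln k\geq D(a_i)/11$.

Suppose there are $\alpha k$ peaked rows, and let the sum of $y_i$ over them be $\beta k$. Let the sum of $D(a_i)$ over the other rows be $\gamma k$. Then $\alpha\leq1.25t$, and we have shown that
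\[
D(\rho)-t\ln k\,\geq\,\beta+\gamma/11-10t/k.
\]
The peaks lie in $\alpha k$ distinct columns. If a row that is not peaked has mass $m_i$ in these columns, then the variational formula for divergence gives $D(a_i)\geq-m_i-\ln(1-\alpha+\alpha/e)\geq0.6\alpha-m_i$. Since all column sums equal $1$, the masses $m_i$ add up to at most $\beta k$. Thus $0.6\alpha(1-\alpha)\leq\beta+\gamma$. Finally, $t\leq\alpha+\gamma$ and $1-t\leq1-\alpha+3\beta$, so
\[
t(1-t)\,\leq\,\alpha(1-\alpha)+3\beta+\gamma\,\leq\,5\beta+3\gamma\,\leq\,40(\beta+\gamma/11).\qedhere
\]
\end{proof}

\section{DP-colorability with few conflicts}\label{sec:few}

\noindent Call a cover \emph{almost $k$-fold} if every list has between $k-3$ and $k$ colors and all but at most $k^{-30}n$ lists have exactly $k$. This section is devoted to the following statement.

\begin{thm}\label{thm:few}
For every $\epsilon>0$, w.h.p.\ every almost $k$-fold cover of $G_0$ has a transversal with at most $\epsilon n$ conflicts.
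\end{thm}

\subsection{Free energy}

\noindent Fix a small constant $w\in(0,1)$, and consider an almost $k$-fold cover $(L,H)$ of $G_0$. All estimates below are uniform in the cover. Identify $L(v)$ with $[k_v]$ and let $\Omega=\prod_v[k_v]$. By adding edges to $H$, we may assume that each matching saturates the smaller of its two lists.

For $\sigma\in\Omega$, let $\hat\sigma\in\R^{V(H)}$ be the vector whose block $\hat\sigma_v\in\R^{L(v)}$ is the indicator of $\sigma_v$ minus the constant $1/k_v$. Note that $\|\hat\sigma\|^2\leq n$. For an edge $e=uv$, let $k_e=\min\{k_u,k_v\}$, and let $A_{uv}$ be the $0/1$ matrix of its matching, multiplied by $(1-w)k_e/(k_e-1)$. Define
\[
\psi_e(\sigma)\,=\,1-\hat\sigma_u^\top A_{uv}\hat\sigma_v.
\]
If $k_u\leq k_v$, then
\[
\hat\sigma_u^\top A_{uv}\hat\sigma_v\,=\,\frac{(1-w)k_e}{k_e-1}\Big(\one[e\text{ is a conflict}]-\frac{\one[\sigma_v\text{ is matched to }L(u)]}{k_e}\Big).
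\]
So $\psi_e(\sigma)=w$ if $e$ is a conflict, and $1\leq\psi_e(\sigma)\leq2$ otherwise. For $F\subseteq E(G_0)$, let $A_F$ be the symmetric matrix indexed by $V(H)$ with blocks $A_{uv}$ for $uv\in F$ and zeros elsewhere.

The \emph{bias} of a random transversal $\sigma$ is the vector $\E\hat\sigma$, and its \emph{free energy} is
\[
\Phi_F(\sigma)\,=\,\sum_{e\in F}\E\ln\psi_e(\sigma)-D(\sigma).
\]
Let $\E^*$ denote expectation under the product of the marginals of $\sigma$. The variational formula for divergence gives $\E\ln\psi_{uv}\leq\ln\E^*\psi_{uv}+\MI(\sigma_u;\sigma_v)$. Hence \eqref{eq:EV} implies
\begin{equation}\label{eq:MF}
\Phi_F(\sigma)\,\leq\,\sum_{e\in F}\ln\E^*\psi_e-\sum_{v\in V}D(\sigma_v)+\epsilon n+Tn\,\iota(\sigma).
\end{equation}
The same definition and inequality apply to a random pair $(\sigma,\sigma')$, with vertex labels $(\sigma_v,\sigma'_v)$ and edge weights $\psi_e(\sigma)\psi_e(\sigma')$.

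In the next two subsections we show that, once boundedly many directions are excluded, any bias lowers the free energy.

\subsection{Large bias}

\noindent The idea of the following proof is that many biased distributions pointing in orthogonal directions average to an unbiased one. Orthogonal replicas play a similar role in Subag's work on spin glasses \cite{Subag}.

\begin{lem}\label{lem:large}
There are $\delta>0$ and $R$, depending only on $k$ and $w$, such that for every $F\subseteq E(G_0)$ there is a subspace $U$ of dimension at most $R$ with the following property. If a random transversal $\sigma$ always satisfies $\|\Pi_U\hat\sigma\|^2\leq\delta n$, and $\Phi_F(\sigma)\geq-k^{-26}n$, then $\|\E\hat\sigma\|^2\leq k^{-12}n$.
\end{lem}

\begin{proof}
Let $M$ be a large integer, $\delta=1/M$, and $R=M^2$. Suppose that no subspace works. Start with $U_0=\{0\}$. For $i\in[M]$, let $\sigma^i$ be a counterexample for $U_{i-1}$, and let $\Sigma_i=\E\,\hat\sigma^i(\hat\sigma^i)^\top$. Obtain $U_i$ from $U_{i-1}$ by adding the eigenvectors of $\Sigma_i$ with eigenvalue greater than $\delta n$. Since $\tr\Sigma_i\leq n$, this raises the dimension by at most $M$. For $i<j$, we have $\Sigma_i\preceq n\Pi_{U_{j-1}}+\delta n\,\Id$, and so $\tr(\Sigma_i\Sigma_j)\leq2\delta n^2$. Thus the average $\Sigma$ of the matrices $\Sigma_i$ satisfies $\|\Sigma\|\leq\sqrt{3\delta}\,n$.

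Choose $i\in[M]$ uniformly, and then let $\sigma$ and $\sigma'$ be independent copies of $\sigma^i$. By convexity of $D$, this pair has free energy at least $-2k^{-26}n$. Also, $\E\langle\hat\sigma,\hat\sigma'\rangle\geq k^{-12}n$. Let $T$ correspond to $\epsilon=k^{-30}$ in Lemma~\ref{lem:EV}. By Lemma~\ref{lem:pin}, there is a set $S$, of size bounded in terms of $k$ alone, such that $\omega=(\sigma_S,\sigma'_S)$ satisfies $T\,\iota((\sigma,\sigma')\mid\omega)\leq k^{-30}$. Conditioning on $\omega$ lowers the free energy by $\Ent(\omega)=O(1)$ on average. Let $\rho_v$ be the conditional law of $(\sigma_v,\sigma_v')$ given $\omega$. Applying \eqref{eq:MF} to each conditional law of the pair, we obtain
\begin{align}
\E_\omega\Big(\sum_{uv\in F}\ln\E_{\rho_u\otimes\rho_v}\big(\psi_{uv}(\sigma)\psi_{uv}(\sigma')\big)-\sum_vD(\rho_v)\Big)\,&\geq\,-3k^{-26}n,\label{eq:pair1}\\
\E_\omega\sum_v(\tr\rho_v-1/k_v)\,&\geq\,\tfrac34k^{-12}n,\label{eq:pair2}
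\end{align}
both with at least $k^{-30}n$ to spare.

If a value of $\omega$ has probability $p$ and $b=\E(\hat\sigma\mid\omega)$, then $p\,bb^\top\preceq\Sigma$. Hence $\E_\omega\|b\|^2\leq k^{2|S|}\sqrt{3\delta}\,n$, and the same holds for $\sigma'$. So, by taking $M$ large, we can make the marginals of the $\rho_v$ as close to uniform as we wish, on average over $v$ and $\omega$. The summands in \eqref{eq:pair1} and \eqref{eq:pair2} are uniformly continuous, and the degrees are bounded. We may therefore replace each $\rho_v$ by the nearest distribution with exactly uniform marginals, keeping both inequalities.

If $k_v=k$, put $C_v=\rho_v-k^{-2}J$ and $t_v=k^2\|C_v\|^2/(k-1)$. Otherwise put $t_v=0$. Edges meeting a short list contribute at most $2\Delta k^{-30}n$ to \eqref{eq:pair1}. For any other edge, with $s=\sqrt{t_ut_v}$,
\[
\E_{\rho_u\otimes\rho_v}\big(\psi_{uv}(\sigma)\psi_{uv}(\sigma')\big)\,=\,1+\tr\big(C_u^\top A_{uv}C_vA_{uv}^\top\big)\,\leq\,1+\frac{s}{k-1}.
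\]
Bounding the second derivative of the logarithm gives
\[
\ln\Big(1+\frac{s}{k-1}\Big)\,\leq\,s\ln\frac{k}{k-1}+\frac{s(1-s)}{2(k-1)^2}.
\]
Moreover, $s(1-s)\leq\sqrt{t_u\cdot t_v(1-t_v)}+\sqrt{t_v\cdot t_u(1-t_u)}$. By Lemma~\ref{lem:basic}\ref{it:spec} and the AM--GM inequality, these edges contribute at most
\[
\frac\Lambda2\ln\frac{k}{k-1}\sum_vt_v+\frac{\Delta}{k^2}\sum_v\Big(\frac{t_v}{\sqrt k}+\sqrt k\,t_v(1-t_v)\Big)\,\leq\,\sum_v\Big(\Big(\ln k-\frac{11}k\Big)t_v+\frac{t_v(1-t_v)}{40}\Big).
\]
Here we used $\frac\Lambda2\ln\frac k{k-1}\leq\ln k-12/k$. By Lemma~\ref{lem:stoch}, the left side of \eqref{eq:pair1} is thus at most $2\Delta k^{-30}n-k^{-1}\E_\omega\sum_vt_v$. But $\tr C_v\leq\sqrt k\,\|C_v\|\leq\sqrt{t_v}$, so \eqref{eq:pair2} and the Cauchy--Schwarz inequality give $\E_\omega\sum_vt_v\geq k^{-24}n/4$. This contradicts \eqref{eq:pair1}.
\end{proof}

\subsection{Small bias}

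\noindent Let $W_F$ be the span of the eigenvectors of $A_F$ with eigenvalue less than $-k^{0.8}$. We bound its dimension by passing from vectors on the cover to vectors on the base graph, in the spirit of the analysis of unique games on expanders by Arora et al.\ \cite{AKK}.

\begin{lem}\label{lem:rank}
For every $F\subseteq E(G_0)$, we have $\dim W_F\leq k^2$.
\end{lem}

\begin{proof}
Let $r=\dim W_F$, and let the columns of $B$ be an orthonormal basis of $W_F$. Let $B_v$ be the block of rows indexed by $L(v)$. Put $Q_v=(B_v^\top B_v)^{1/2}$ and $m_v=\|Q_v\|^2$. Then $\sum_vQ_v^2=\Id$, $\sum_vm_v=r$, and each $Q_v$ has rank at most $k$. Write $\|\cdot\|_{S_p}$ for the Schatten norms. As $A_{uv}$ has operator norm at most $2$, polar decomposition and H\"older's inequality give
\begin{align*}
|\tr(B_u^\top A_{uv}B_v)|\,\leq\,2\|Q_vQ_u\|_{S_1}\,&\leq\,2\|Q_v^{1/2}\|_{S_4}\|Q_v^{1/2}Q_u^{1/2}\|_{S_2}\|Q_u^{1/2}\|_{S_4}\\
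&=\,2(m_um_v)^{1/4}\tr(Q_uQ_v)^{1/2}.
\end{align*}
Summing over all pairs of vertices, we also have
\[
\sum_{u,v}\tr(Q_uQ_v)\,\leq\,\sqrt k\sum_{u,v}\|Q_uQ_v\|\,\leq\,n\sqrt k\Big(\sum_{u,v}\tr(Q_u^2Q_v^2)\Big)^{1/2}\,=\,n\sqrt{kr}.
\]
So, by Lemma~\ref{lem:basic}\ref{it:spec}, the nonnegative numbers $\tr(Q_uQ_v)$ sum to at most $\Delta\sqrt{kr}+k^{0.55}r$ over ordered pairs of adjacent vertices. The numbers $\sqrt{m_um_v}$ sum to at most $\Delta r$ over these pairs. By the Cauchy--Schwarz inequality,
\[
k^{1.6}r^2\,\leq\,\tr(B^\top A_FB)^2\,\leq\,4\Delta r\big(\Delta\sqrt{kr}+k^{0.55}r\big).
\]
For large $k$, this gives $\sqrt r\leq8\Delta^2k^{-1.1}\leq k$.
\end{proof}

\begin{lem}\label{lem:small}
Let $F\subseteq F'\subseteq E(G_0)$, where $F'\setminus F$ is a matching. If a random transversal $\sigma$ has bias $b$ with $\|b\|^2\leq k^{-12}n$, then
\[
\sum_{e\in F'}\ln\E^*\psi_e\,\leq\,0.99\sum_vD(\sigma_v)+2\Delta\|\Pi_{W_F}b\|^2.
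\]
\end{lem}

\begin{proof}
First we note that every set $Y$ of at most $k^{-7}n$ colors spans at most $\frac54|Y|$ edges of $H$. Indeed, if $V_j=\{v:|Y\cap L(v)|\geq j\}$, then $e(H[Y])\leq\sum_{j\geq1}e(G_0[V_j])$, and Lemma~\ref{lem:basic}\ref{it:sparse} applies.

For $x\in L(v)$, put $D_x=\phi(k_vb_x)/k_v$, so that $\mathcal D=\sum_xD_x$ equals $\sum_vD(\sigma_v)$. Let $S=\{x:b_x>k^{-0.9}\}$; then $|S|\leq k^{-10}n$. Write $b=h+\ell$, where $h$ is supported on $S$ and $\ell$ on its complement. We have
\begin{equation}\label{eq:Dx}
D_x\geq k^{0.9}b_x^2\quad(x\notin S),\qquad D_x\geq b_x(\ln(kb_x)-2)\geq b_x\quad(x\in S).
\end{equation}
Since $h$ and $A_{F'}$ have nonnegative entries,
\[
\sum_{e\in F'}\ln\E^*\psi_e\,\leq\,-\tfrac12b^\top A_{F'}b\,\leq\,-\tfrac12\ell^\top A_{F'}\ell-h^\top A_{F'}\ell.
\]
We bound the two terms in turn, writing $\Pi=\Pi_{W_F}$.

At most $k^{-7}n$ colors lie within distance $2$ of $S$ in $H$. They induce a $2$-degenerate graph, which has an orientation with out-degrees at most $2$ and in-degrees at most $\Delta$. So the restriction of $A_F$ to these colors has operator norm at most $3\sqrt\Delta$. It follows that
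\[
\|\Pi h\|\,\leq\,k^{-1.6}\|A_F^2h\|\,\leq\,9\Delta k^{-1.6}\|h\|.
\]
Also, $-A_{F'}\preceq(k^{0.8}+2)\Id+2\Delta\Pi$. By \eqref{eq:Dx}, $\|\ell\|^2\leq k^{-0.9}\mathcal D$ and $\|h\|^2\leq\mathcal D$. Therefore
\begin{equation}\label{eq:low}
-\tfrac12\ell^\top A_{F'}\ell\,\leq\,k^{0.8}\|\ell\|^2+2\Delta\|\Pi h\|^2+2\Delta\|\Pi b\|^2\,\leq\,0.01\mathcal D+2\Delta\|\Pi b\|^2.
\end{equation}

For the second term, let $\eta(a)=e^{-a}-1+a$. Convex duality gives $-as\leq\phi(s)+\eta(a)$. On $(0,\infty)$, the function $\eta$ is increasing and $\eta(a)/a^2$ is decreasing. For $y\notin S$, let $s_y$ be the sum of $h_x$ over the neighbors $x$ of $y$ in $H$, so that $0\leq(A_{F'}h)_y\leq\frac{k-3}{k-4}s_y$. For $y\in L(v)\setminus S$, taking $a=(A_{F'}h)_y/0.98$ and $s=k_v\ell_y$ yields
\[
-(A_{F'}h)_y\,\ell_y\,\leq\,0.98D_y+\frac{1.03}{k}\,\eta(s_y).
\]
We claim that the last terms add up to at most $0.98\sum_{x\in S}D_x$. Together with \eqref{eq:low}, this will prove the lemma.

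The colors $y$ with exactly one neighbor in $S$ contribute at most $\sum_{x\in S}2.27\,\eta(h_x)\ln k$. If $h_x\geq k^{-0.1}$, then $\eta(h_x)\leq h_x/e$ and $D_x\geq h_x(0.9\ln k-2)$. If $h_x<k^{-0.1}$, then $\eta(h_x)\leq h_x^2\leq k^{-0.1}D_x$. In both cases, $2.27\,\eta(h_x)\ln k\leq0.95D_x$.

Let $S'$ be the set of colors outside $S$ with at least two neighbors in $S$, and let $m$ be the number of edges between $S$ and $S'$. Then $2|S'|\leq m\leq\frac54(|S|+|S'|)$, so $m\leq\frac{10}3|S|$. As $\eta(s_y)\leq s_y$, these colors contribute at most $1.03m/k\leq4k^{-0.1}\sum_{x\in S}D_x$. The claim follows.
\end{proof}

\subsection{Adding the edges one at a time}

\noindent We now combine pinning with the successive addition of constraints, as is done in rigorous versions of the cavity method; see, e.g., \cite{CKPZ}. In our setting the next constraint is not independent of the earlier ones, and a counting argument takes the place of independence.

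\begin{proof}[Proof of Theorem~\ref{thm:few}]
Partition $E(G_0)$ into $N=O(1)$ matchings $M_1,\ldots,M_N$, each with at most $k^{-27}n$ edges, and let $F_i=M_1\cup\dots\cup M_i$. Let $U$ be the sum, over $0\leq i\leq N$, of the spaces $W_{F_i}$ and the subspaces given by Lemma~\ref{lem:large} for $F_i$. By Lemma~\ref{lem:rank}, $\dim U\leq R'$ for a constant $R'=R'(k,w)$.

A \emph{test set} is a subset of $\Omega$ defined by at most $R'$ inequalities $|\langle z,\hat\sigma\rangle|\leq n$, where each $z$ is an integer vector with $\|z\|\leq2\sqrt n\ln n$. There are $(\ln n)^{O(n)}$ test sets. By Chebyshev's inequality, each contains a $1-o(1)$ fraction of $\Omega$. Multiply an orthonormal basis of $U$ by $\sqrt n\ln n$ and round all coordinates to the nearest integer. Rounding changes an inner product with $\hat\sigma$ by at most $n$, so we obtain a test set $K$ on which $\|\Pi_U\hat\sigma\|^2\leq4R'n/\ln^2n=o(n)$.

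For $F\subseteq E(G_0)$, define
\[
Z(F)\,=\,\frac1{|\Omega|}\sum_{\sigma\in K}\prod_{e\in F}\psi_e(\sigma),
\]
and choose $\sigma\in K$ with probability proportional to $\prod_{e\in F}\psi_e(\sigma)$. Let $S$ be the lexicographically first set with $|S|\leq\sqrt n$ and $\iota(\sigma\mid\sigma_S)\leq n^{-1/2}\ln k$; it exists by Lemma~\ref{lem:pin}. Call a pair $uv$ \emph{$F$-correlated} if $\MI(\sigma_u;\sigma_v\mid\sigma_S)>n^{-1/4}$. There are at most $n^{7/4}\ln k$ such pairs. Finally, put
\[
\beta_v(F)\,=\,\E\big\|\E(\hat\sigma_v\mid\sigma_S)\big\|^2.
\]

\begin{cl}\label{cl:stable}
If $F_{i-1}\subseteq F\subseteq F_i$ and $\ln Z(F)\geq-k^{-27}n$, then $\sum_v\beta_v(F)\leq-100\ln Z(F)+o(n)$.
\end{cl}

To see this, let $\sigma^\omega$ denote $\sigma$ conditioned on $\sigma_S=\omega$. Then $\Phi_F(\sigma^\omega)=\ln Z(F)+\ln\Prob(\sigma_S=\omega)$. Outside a set of values $\omega$ of total probability at most $e^{-\sqrt n}$, this is at least $\ln Z(F)-O(\sqrt n)$. For such $\omega$, the bound $\psi_e\leq2$ gives $\Phi_{F_{i-1}}(\sigma^\omega)\geq-k^{-26}n$. By Lemma~\ref{lem:large}, the bias $b$ of $\sigma^\omega$ satisfies $\|b\|^2\leq k^{-12}n$. Now Lemma~\ref{lem:small} and \eqref{eq:MF}, with $(\epsilon,T)=(\epsilon_n,n^{1/4})$, give
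\[
\ln Z(F)\,\leq\,-0.01\sum_vD(\sigma_v^\omega)+o(n)+n^{5/4}\,\iota(\sigma^\omega).
\]
By Pinsker's inequality, $\|b_v\|^2\leq D(\sigma_v^\omega)$. Averaging over $\omega$ proves the claim.

Let $m=e(G_0)$. Call an ordering of $E(G_0)$ \emph{admissible} if it lists $M_1,\ldots,M_N$ in this order and obeys the following rule: when $F$ is the set of edges listed so far and $r$ edges of the current matching remain, the next edge $uv$ satisfies
\begin{equation}\label{eq:adm}
\beta_u(F)+\beta_v(F)\,\leq\,\frac2r\sum_{x\in V}\beta_x(F).
\end{equation}
At least $r/2$ edges qualify at each step. Since $j!\geq n^je^{-n}$ for all $j$, there are at least $2^{-m}\prod_i|M_i|!\geq n^me^{-O(n)}$ admissible orderings.

\begin{cl}\label{cl:order}
W.h.p., for every almost $k$-fold cover there is an admissible ordering $e_1,\ldots,e_m$ in which $e_j$ is $\{e_1,\ldots,e_{j-1}\}$-correlated for fewer than $n/\sqrt{\ln n}$ indices $j$.
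\end{cl}

Call a sequence of $m\leq\Delta n$ distinct pairs of vertices \emph{predictable} if it has at least $n/\sqrt{\ln n}$ such indices for some choice of list sizes, matchings, and test set. To count predictable sequences, first choose the list sizes, the test set, the set of correlated indices, and, for each position $j$, the matching of $e_j$ as a subset of $[k]^2$. This can be done in $(\ln n)^{O(n)}$ ways. Then choose the pairs in order. At each position, the correlated pairs are determined by the earlier choices. So the number of predictable sequences of length $m$ is at most
\[
(\ln n)^{O(n)}\,n^{2m}\big(n^{-1/4}\ln k\big)^{n/\sqrt{\ln n}}\,\leq\,n^{2m}\exp\big(-\tfrac15n\sqrt{\ln n}\big).
\]
By \eqref{eq:weight} and Markov's inequality, w.h.p.\ $E(G_0)$ has at most $n^{e(G_0)}(\ln n)^{-n}$ predictable orderings. This is less than the number of admissible orderings for any cover, which proves the claim.

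Add the edges in an order given by Claim~\ref{cl:order}, and let $\mathcal L$ be the largest value of $-\ln Z(F)$ seen so far. Initially, $0\leq\mathcal L=o(1)$. Adding $e=uv$ multiplies $Z$ by $\E\psi_e(\sigma)\geq w$, so no step increases $\mathcal L$ by more than $\ln(1/w)$. If $e$ is not $F$-correlated, then Pinsker's inequality gives $1-\E\psi_e(\sigma)\leq\beta_u(F)+\beta_v(F)+O(n^{-1/8})$, and the increase is at most $1/w$ times this bound.

We show by induction on $i$ that $\mathcal L=o(n)$ after $M_i$ has been added. Fix $\xi>0$. Suppose that at least $\xi n$ edges of $M_i$ remain and $\mathcal L\leq k^{-27}n$. By \eqref{eq:adm} and Claim~\ref{cl:stable}, an edge that is not correlated increases $\mathcal L$ by at most
\[
\frac{200\,\mathcal L}{w\xi n}+o(1).
\]
There are at most $n$ such steps, and the correlated edges contribute $o(n)$ in total. Hence $\mathcal L$ stays below $e^{200/(w\xi)}\cdot o(n)=o(n)$ until fewer than $\xi n$ edges remain. These add at most $\xi n\ln(1/w)$. As $\xi$ is arbitrary, the induction step follows.

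Thus $Z(E(G_0))\geq e^{-o(n)}$, and some transversal has $\prod_e\psi_e(\sigma)\geq e^{-o(n)}$. If it has $j$ conflicts, then $2^{\Delta n}w^j\geq e^{-o(n)}$. So $j\leq\epsilon n$, provided $w$ was chosen small enough.
\end{proof}

\section{DP-colorability with no conflicts}\label{sec:none}

\subsection{The cost of a weight function}

\noindent Let $p=1-k^{-32}$. A \emph{subcube} $Q$ of $[k]^W$ is obtained by prescribing the colors of $\codim Q$ vertices of $W$. For $f\colon[k]^W\to[0,\infty)$, define
\[
\cost(f)\,=\,\min\Big\{\sum_Qy_Q\,p^{\codim Q}\ :\ y_Q\geq0,\ \sum_Qy_Q\one_Q\geq f\Big\}.
\]
This is a weighted form of Talagrand's fractional covers \cite{Talagrand}. The cost is monotone, subadditive, and positively homogeneous. Small cost means that deleting a few random colors is likely to destroy all transversals of large weight. We write $f|_{u=x}$ for the function on $[k]^{W\setminus\{u\}}$ obtained by giving $u$ the color $x$.

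\begin{lem}\label{lem:cost}
There are $B\geq1$ and $c\in(0,1)$, depending only on $k$, such that the following hold for all $f\colon[k]^W\to[0,1]$ and $u\in W$.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item\label{it:fix} All but at most one color $x$ satisfy $\cost(f|_{u=x})\leq\cost(f)$.
\item\label{it:ban} All but at most one color $x$ satisfy $\cost(f\cdot\one[\sigma_u\neq x])\geq\cost(f)/2$.
\item\label{it:few} Let $\pi$ be a permutation of $[k]$, let $s\geq1$ be an integer, and let $t\geq ke^{-cs}$. If $\cost(f)>Bt$, then fewer than $s$ vertices $v\in W\setminus\{u\}$ satisfy $\cost(f\cdot\one[\sigma_v\neq\pi(\sigma_u)])\leq t$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x\neq x'$, and restrict an optimal family of subcubes to $u=x$ and to $u=x'$. A subcube that does not prescribe $u$ appears in both restrictions at its old price. Any other subcube appears in at most one, at $1/p\leq2$ times its old price. Thus $\cost(f|_{u=x})+\cost(f|_{u=x'})\leq2\cost(f)$, which gives \ref{it:fix}. Part \ref{it:ban} follows from $f\leq f\cdot\one[\sigma_u\neq x]+f\cdot\one[\sigma_u\neq x']$.

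For \ref{it:few}, choose $a\in(0,1/2)$ so small that $(e/a)^ap^{1-a}<1$. Write this number as $e^{-c}$, and let $B=1+1/a$. Suppose that $S$ is a set of $s$ vertices with the stated property. Let $E$ be the set of $\sigma$ such that $\sigma_v\neq\pi(\sigma_u)$ for fewer than $as$ vertices $v\in S$. Then $E$ is covered by at most $k(e/a)^{as}$ subcubes of codimension at least $(1-a)s$, so $\cost(\one_E)\leq ke^{-cs}\leq t$. Since
\[
f\,\leq\,\one_E+\frac1{as}\sum_{v\in S}f\cdot\one[\sigma_v\neq\pi(\sigma_u)],
\]
we get $\cost(f)\leq Bt$, a contradiction.
\end{proof}

\subsection{Relaxation Procedure}

\noindent Suppose that $G$ satisfies Lemma~\ref{lem:basic}\ref{it:trim} and \ref{it:sparse} but is not colorable from some $k$-fold cover. We may assume that all matchings are perfect. List the edges of $G$ as $e_j=u_jv_j$ for $j\in[m]$, where $u_j<v_j$ and $u_1\leq\dots\leq u_m$. We call $v_j$ the \emph{head} of $e_j$. Let $\pi_j$ be the permutation such that $e_j$ is a conflict exactly when $\sigma_{v_j}=\pi_j(\sigma_{u_j})$. For a small constant $\zeta>0$, to be chosen in Lemma~\ref{lem:abort}, set
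\[
s=\lceil\zeta n\rceil,\qquad\theta=\frac{c\zeta}{8B\Delta},\qquad t_j=ke^{-cs}(1+2B\theta)^j,\qquad r=\lfloor k^{-40}n\rfloor.
\]

The procedure below maintains a set $X\subseteq V$, a coloring $\tau\colon X\to[k]$, and a collection of \emph{bans}, each forbidding one color at one vertex. Every edge is \emph{hard}, \emph{soft}, or \emph{cut}. These data define a \emph{weight function} $f$ on $[k]^{V\setminus X}$. We set $f(\sigma)=0$ if $\sigma\cup\tau$ violates a ban or has a conflict on a hard edge. Otherwise $f(\sigma)=\theta^{\,i}$, where $i$ is the number of its conflicts on soft edges. Cut edges are ignored.

A color is \emph{available} at an uncolored vertex if it is not banned there and does not conflict with $\tau$ along an uncut edge. To \emph{fix} a vertex is to extend $\tau$ to it by an available color that does not increase $\cost(f)$. To \emph{close} $X$ is to add to it, as long as possible, a vertex joined to it by at least two uncut edges. Closures of this kind were used by {\L}uczak \cite{Luczak}.

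\begin{proc}[Relaxation Procedure]\label{proc}
Initially, all edges are hard and there are no bans. Let $X$ be the set of vertices of degree greater than $\Delta$, close $X$, and fix its vertices. Then do the following for $j=1,\ldots,m$.
\begin{enumerate}
\item If $e_j$ meets $X$, go on to the next edge.
\item Let $g$ be the weight function computed with $e_j$ ignored, so that $f=g\cdot\one[\sigma_{v_j}\neq\pi_j(\sigma_{u_j})]$. If $\cost(g)\leq2Bt_{j-1}$, make $e_j$ soft and go on to the next edge.
\item Otherwise, choose a color $x$ available at $u_j$ such that $\cost(f|_{u_j=x})\leq\cost(f)$ and
\[
\cost(g_j)>Bt_{j-1},\qquad\text{where}\quad g_j=g\cdot\one[\sigma_{v_j}\neq\pi_j(x)].
\]
Cut $e_j$, ban $\pi_j(x)$ at $v_j$, and add $u_j$ to $X$ with color $x$.
\item If $v_j$ is the head of an earlier cut edge, add $v_j$ to $X$ as well. If it is not, call the cut \emph{useful}. Close $X$ and fix its uncolored vertices.
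\item If $r$ edges have been cut, \emph{abort}.
\end{enumerate}
\end{proc}

\begin{lem}\label{lem:inv}
All choices in Procedure~\ref{proc} can be made. After the initialization (when $j=0$) and after each step $j$:
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $|X|\leq10k^{-40}n$;
\item $\tau$ violates no ban and has no conflict on an uncut edge;
\item every vertex outside $X$ has at most one ban and at most one uncut edge to $X$;
\item $\cost(f)\leq t_j$.
\end{enumerate}
\end{lem}

\begin{proof}
At most $a=\lceil3k^{-40}n\rceil$ vertices enter $X$ other than by closing. If $|X|$ reached $3a$, then $X$ would span at least $4a$ edges, contrary to Lemma~\ref{lem:basic}\ref{it:sparse}. This proves (i), and shows that $G[X]$ is $2$-degenerate. Parts (ii) and (iii) hold by construction.

In item 3, at most two colors are unavailable at $u_j$, and Lemma~\ref{lem:cost}\ref{it:fix} and \ref{it:ban} exclude at most two more. We fix the other new vertices in an order in which each has at most two earlier neighbors among them. Each has at most two bans and at most four uncut edges to colored vertices, so Lemma~\ref{lem:cost}\ref{it:fix} provides a color.

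Initially $f=0$, because the cover is not colorable. Making $e_j$ soft replaces $f$ by a function that is at most $f+\theta g$, whose cost is at most $(1+2B\theta)t_{j-1}=t_j$. Once $u_j$ has color $x$, the hard edge $e_j$ is equivalent to the new ban. So item 3 replaces $f$ by $f|_{u_j=x}$, and neither it nor item 4 increases the cost. This proves (iv).
\end{proof}

The next lemma is an encoding argument in the spirit of entropy compression \cite{MT}. The point is that $g_j$ can be computed from the \emph{set} of bans, without knowing which of them came from $e_j$.

\begin{lem}\label{lem:abort}
If $\zeta$ is small enough in terms of $k$, then w.h.p.\ there is no cover of $G$ for which a run of Procedure~\ref{proc} aborts.
\end{lem}

\begin{proof}
The \emph{record} of an aborted run consists of the following data:
\begin{itemize}
\item the number $m$ and the sequences $(u_j)$ and $(\pi_j)$;
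\item for each $j$, the final status of $e_j$ and, if it was cut, whether the cut was useful;
\item the set of vertices of degree greater than $\Delta$, and the final coloring $\tau$;
\item the set of bans created by useful cuts, as an unordered subset of $V\times[k]$.
\end{itemize}
Since $m\leq\Delta n$ and $(u_j)$ is nondecreasing, there are at most $C_2^n$ records, where $C_2$ depends on $k$ but not on $\zeta$. Each vertex is the head of at most two cut edges, and exactly the first of these cuts is useful. So the number $r'$ of useful cuts is at least $r/2$.

Fix a record. We count the graphs that can produce it. First choose the heads of all edges other than the useful cuts, in at most $n^{m-r'}$ ways. This determines $X$ at every moment. Indeed, we know which vertices enter $X$ other than by closing, and when. An edge that is eventually cut plays no part in closing, since it is disjoint from $X$ until it is cut. All other edges are known. Colors are never changed, so $\tau$ is also known at every moment.

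Now choose the heads of the useful cuts in \emph{decreasing} order of $j$. When we come to $j$, the function $g_j$ is determined. To verify this, note that $g_j$ depends only on $X$ and $\tau$ just before step $j$, on the edges that are uncut after step $j$ and their status, and on the bans in force after step $j$. These edges are known, because the heads of later cuts have been chosen. The bans from cuts that are not useful are known. The other bans in force are obtained from the recorded set by removing the bans at the heads of later useful cuts.

Moreover, with $f$ denoting the weight function just before step $j$,
\[
\cost(g_j)>Bt_{j-1}\qquad\text{and}\qquad\cost\big(g_j\cdot\one[\sigma_{v_j}\neq\pi_j(\sigma_{u_j})]\big)\,\leq\,\cost(f)\,\leq\,t_{j-1}.
\]
By Lemma~\ref{lem:cost}\ref{it:few}, there are at most $s-1\leq\zeta n$ possibilities for $v_j$.

Thus a record with $m$ edges arises from at most $n^m\zeta^{r/2}$ graphs. By \eqref{eq:weight}, the probability that some run aborts is at most $(CC_2)^n\zeta^{r/2}$. This is $o(1)$ if $\zeta$ is small enough.
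\end{proof}

\subsection{DP-colorability from every cover}

\noindent We can now prove the main result.

\begin{mainthm}
There are absolute constants $C_0$ and $k_0$ with the following property. Fix $k\geq k_0$ and $3\leq d\leq d_k-C_0$, and let $G$ be $G(n,d/n)$ or $G_{n,d}$. Then w.h.p.\ $G$ is $\mathcal H$-colorable for every $k$-fold cover $\mathcal H$.
\end{mainthm}

\begin{proof}
Take $\zeta$ from Lemma~\ref{lem:abort}, and choose $\epsilon>0$ with $\theta^{\epsilon}\geq e^{-c\zeta/2}$. W.h.p.\ $G$ satisfies the conclusions of Lemma~\ref{lem:basic}, Lemma~\ref{lem:abort}, and Theorem~\ref{thm:few} for this $\epsilon$. Suppose that such a graph has an uncolorable $k$-fold cover, and run Procedure~\ref{proc}. It does not abort. At the end, every edge disjoint from $X$ is soft and belongs to $G_0$, and
\[
\cost(f)\,\leq\,t_m\,\leq\,ke^{-3c\zeta n/4}.
\]

Let $(y_Q)$ attain this cost. Independently for each $v\notin X$, with probability $k^{-31}$ delete a uniformly random color from $L(v)$. A subcube $Q$ prescribes no deleted color with probability $p^{\codim Q}$. By Markov's inequality, there is an outcome in which at most $3k^{-31}n$ colors are deleted and the sum of $y_Q$ over these subcubes is at most $2t_m$. Then $f(\sigma)\leq2t_m$ for every $\sigma$ that avoids the deleted colors.

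Next, delete all unavailable colors at the vertices outside $X$. By Lemma~\ref{lem:inv}, each vertex loses at most two more colors. Only neighbors of $X$ are affected, and there are at most $k^{-40}n+\Delta|X|\leq k^{-38}n$ of these. Keeping the full lists on $X$, we obtain an almost $k$-fold cover of $G_0$. By Theorem~\ref{thm:few}, it has a transversal with at most $\epsilon n$ conflicts. Let $\sigma$ be its restriction to $V\setminus X$. Then $\sigma\cup\tau$ violates no ban and has no conflict on an uncut edge meeting $X$. Therefore
\[
e^{-c\zeta n/2}\,\leq\,\theta^{\epsilon n}\,\leq\,f(\sigma)\,\leq\,2ke^{-3c\zeta n/4},
\]
which is false for large $n$.
\end{proof}

\section{DP-thresholds for random graphs}\label{sec:cor}

\noindent It remains to combine Theorem~\ref{thm:main} with the first moment bounds.

\begin{proof}[Proof of Corollary~\ref{cor:equal}]
Choose $k$ with $d_{k-1}<d\leq d_k$. Then w.h.p.\ $\chi(G)\geq k$ \cite{AN,AM}. For large $k$ we have $d\leq d_{k+1}-C_0$, so Theorem~\ref{thm:main} gives $\chi_{DP}(G)\leq k+1$ w.h.p. If $d\leq d_k-C_0$, it gives $\chi_{DP}(G)\leq k$.
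\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Let $j=k-1$. The expected number of transversals without conflicts in a random $j$-fold cover is $j^n(1-1/j)^{e(G)}$. W.h.p.\ $e(G)=(d/2+o(1))n$. Since $d>(2j-1)\ln j$ and $-\ln(1-1/j)>2/(2j-1)$, the expectation is $e^{-\Omega(n)}$. The statement about $k$-fold covers follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:girth}]
For fixed $d$ and $g$, the probability that $G_{n,d}$ has girth at least $g$ is bounded away from $0$ for large $n$ \cite{Wormald}. So some such graph satisfies the conclusion of Theorem~\ref{thm:main} for the least $k$ with $d\leq d_k-C_0$. This $k$ equals $(1/2+o(1))d/\ln d$, and the matching lower bound is in \eqref{eq:gap}.
\end{proof}

\end{document}
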